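# The range of the signature: a Paley–Wiener theorem for rough paths

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine which tensor series are signatures, a problem posed by Hambly and Lyons. A group-like series is the signature of a path of length at most $L$ if and only if its $n$-th level has norm at most $L^n/n!$. For $p>1$, decay of the levels does not suffice. We give an explicit family of linear inequalities that characterises the signatures of $p$-rough paths for every $p\ge1$. The optimal exponential rate in these inequalities is the $p$-variation of the tree-reduced path. We also characterise the expected signatures of random rough paths with uniformly bounded $p$-variation.

## 1. Introduction

The signature of a path $\gamma$ in $\mathbb R^d$ is the family of iterated integrals
$$S(\gamma)_{i_1\dots i_n}=\int_{t_1<\dots<t_n}d\gamma^{i_1}_{t_1}\cdots d\gamma^{i_n}_{t_n}.$$
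It is group-like, and it determines the path up to tree-like pieces [HL, BGLY]. Its entries are the monomials of path space. Cuchiero, Guo and Primavera [CGP] prove a functional Itô formula and a Taylor expansion in these monomials, for functionals of rough paths that come from functions on the group-like elements.

Which group-like elements are signatures? Hambly and Lyons [HL, Introduction] posed the problem: "Identify those elements of the tensor algebra that are signatures of paths". Boedihardjo, Geng and Wang [BGW, §1.3] restate it, and suggest factorial decay as the natural condition for bounded variation.

### 1.1 Previous results

* Every *truncated* group-like element is a truncated signature [FV, Ch. 7]. Le Donne and Züst [LZ] identify the signatures of rectifiable paths with the elements whose truncations have bounded Carnot–Carathéodory norms. These norms are themselves infima over paths. See [MPS] for the metric geometry of $p$-variation signatures.
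* Lyons [Ly] proved the necessary condition $|g_w|\le C^{n}/n!^{1/p}$, $n=|w|$, for the signature $g$ of a $p$-rough path.
* Medwed [Me] recently proved the length conjecture, after special cases in [HL, BG2]: *if* $g$ is the signature of a tree-reduced path of finite length $L$, then $(n!\|g_n\|)^{1/n}\to L$. For $p>1$, tail asymptotics have been studied for Brownian motion [BG1] and pure rough paths [BGS, LG].
* Chevyrev and Lyons [CL] gave conditions under which an expected signature determines a law. Zhao [Zh, Thm 19.3] shows that a shuffle-positive series with positive radius of convergence is the mean of a law on *group-like elements*.

To my knowledge, no condition on the coefficients was known to characterise signatures, for any $p$.

### 1.2 Results

Fix $p\ge1$ and put $\alpha=1/p$. Let $\mathcal P$ be the real span of words in the letters $1,\dots,d$. We write concatenation as juxtaposition and **the shuffle product as $*$**. A real tensor series $\Phi=(\Phi_w)$ is a linear functional $\langle\Phi,\cdot\rangle$ on $\mathcal P$. It is *group-like* if $\Phi_\emptyset=1$ and it is multiplicative for $*$. The group-like series form a group $G$ under $(gh)_w=\sum_{w=uv}g_uh_v$. We give $G$ the topology of coordinatewise convergence and set
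$$\rho(h)=\sup_{w\ne\emptyset}\big(|w|!^{\alpha}|h_w|\big)^{1/|w|}.$$

A *$p$-rough path* is a continuous map $x:[0,1]\to G$ with $x_0=1$ and
$$\|x\|_p:=\sup_{t_0<\dots<t_m}\Big(\sum_i\rho(x_{t_i,t_{i+1}})^p\Big)^{1/p}<\infty,\qquad x_{s,t}=x_s^{-1}x_t .$$
Its signature is $x_1$. By Lyons' extension theorem [Ly, Thm 2.2.1], these are exactly the full lifts of the usual continuous weakly geometric $p$-rough paths. Moreover, $\|x\|_p$ is equivalent to the usual homogeneous $p$-variation norm, with constants depending only on $p$ and $d$.

A *monomial* is a shuffle product of words. A *layered word* with $k$ layers is a concatenation $f=f_1\cdots f_k$ of monomials of positive degree. Let $n$ be its degree. On expansion, $f$ is a sum of words of length $n$. Let $\#f$ be their number, counted with multiplicity.

**Definition.** The *$p$-type* $\tau_p(\Phi)\in[0,\infty]$ is the infimum of all $L>0$ for which there is an $A$ such that
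$$|\langle\Phi,f\rangle|\le A^kL^n\Big(\frac{\#f}{n!}\Big)^{1/p}\quad\text{for all layered words } f. \tag{1}$$

**Theorem 1.** *Let $p\ge1$. A group-like series $g$ is the signature of a $p$-rough path if and only if, for some $C$,*
$$|\langle g,f\rangle|\le C^n\Big(\frac{\#f}{n!}\Big)^{1/p}\quad\text{for all layered words } f. \tag{2}$$
*In that case $\tau_p(g)=\min\{\|x\|_p: x_1=g\}$.*

For a single word, (2) is Lyons' estimate. In general it is a cancellation condition: a sum of $\#f$ coefficients may exceed Lyons' bound only by the factor $(\#f)^{1/p}$. For $p=2$ this is square-root cancellation.

The tree-reduced path is obtained from any $x$ by erasing loops [BGLY, Lemma 4.6], so it attains the minimum. Thus Theorem 1 also extends the length formula to every $p$. The càdlàg rough paths of [CGP] have the same set of signatures, since their signatures are defined through continuous Marcus transforms.

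For $p=1$ no cancellation is required, and the result extends to a real Banach space $V$. Complete each $V^{\otimes n}$ in a norm between the injective and projective norms. Assume that the functionals $\xi_1\otimes\dots\otimes\xi_n$, $\xi_i\in V^*$, separate points. This is automatic in finite dimensions, and for the injective and Hilbert–Schmidt norms. Call $g=(1,g_1,g_2,\dots)$ group-like if its image under every bounded linear map $V\to\mathbb R^d$ is group-like.

**Theorem 2.** *For a group-like $g$ over $V$ and $L\ge0$, the following are equivalent.*

1. *$g$ is the signature of a continuous path in $V$ of length at most $L$.*
2. *$\|g_n\|\le L^n/n!$ for all $n$.*
3. *$\limsup_n(n!\|g_n\|)^{1/n}\le L$.*

The new content is that a path exists. For $g$ already known to come from a path of finite length, the equivalence is Medwed's theorem.

Call $\Phi$ a *state* if $\Phi_\emptyset=1$ and $\langle\Phi,u*u\rangle\ge0$ for all $u\in\mathcal P$.

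**Theorem 3.** *A series $\Phi$ is the expected signature of a random $p$-rough path with $\|x\|_p\le L$ almost surely if and only if $\Phi$ is a state and $\tau_p(\Phi)\le L$.*

No decay slower than that of Theorem 2 forces a path to exist, however rough.

**Proposition 4.** *Let $d\ge2$ and $0<a_n\to\infty$. There is a $g\in G$ with $|g_w|\le a_n^n/n!$ for all $|w|=n\ge1$ that is not the signature of a $p$-rough path for any $p$.*

Section 6 applies Theorem 3 to invert the signature of any path of finite length by semidefinite programming.

### 1.3 Method

If $g$ is the signature of a smooth path $\gamma$ with lift $x$, and $b_1,\dots,b_k$ are letters, then
$$\langle g,f_0b_1f_1\cdots b_kf_k\rangle=\int_{0=t_0<t_1<\dots<t_{k+1}=1}\ \prod_{j=0}^k\langle x_{t_j,t_{j+1}},f_j\rangle\,d\gamma^{b_1}_{t_1}\cdots d\gamma^{b_k}_{t_k}. \tag{3}$$
The right side is a measure on the ways of cutting the path into $k+1$ pieces. The left side makes sense without a path. We show that it defines a distribution on a compact group, and that (1) confines its support to factorisations of bounded $p$-variation. A weak form of the functional Itô formula then shows that these factorisations can be refined. The path is a limit of finer and finer factorisations.

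Several ingredients are borrowed. Medwed [Me] uses moments to detect the supports of measures like (3) when the path is given. Related functionals are the "multitangents" of [DGG]. Unitary developments are used as in [CL]. The necessity proof uses Gubinelli's controlled paths [Gu], and (2) is analogous to the tree-factorial estimate of [Gu, Bo].

## 2. Preliminaries

Let $\bar w$ denote the reversed word, so that $(h^{-1})_w=(-1)^{|w|}h_{\bar w}$ for $h\in G$. Define $\rho_N$ like $\rho$, using only words with $|w|\le N$. Since $\binom ni^\alpha\le\binom ni$,
$$\sum_{i+j=n}\frac{a^ib^j}{(i!\,j!)^\alpha}\le\frac{(a+b)^n}{n!^\alpha}\qquad(a,b\ge0). \tag{4}$$
Hence $\rho$ and $\rho_N$ are subadditive. They are also invariant under inversion. The set $G(L)=\{\rho\le L\}$ is compact, and $G_\rho=\{\rho<\infty\}$ is a group.

Let $\Omega(L)$ be the set of paths $x$ in $G$ with $x_0=1$ and $\rho(x_{s,t})\le L|t-s|^\alpha$. By Arzelà–Ascoli, it is compact and metrisable under uniform convergence of each coordinate. Its elements satisfy $\|x\|_p\le L$. Conversely, every $p$-rough path with $\|x\|_p\le L$ is a time change of an element of $\Omega(L)$ [FV, Prop. 5.14]. So
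$$\mathcal S(L)=\{x_1:x\in\Omega(L)\}$$
is the set of signatures of paths with $\|x\|_p\le L$. It is compact, and by compactness
$$\bigcap_{L'>L}\mathcal S(L')=\mathcal S(L). \tag{5}$$

For a monomial or layered word $f$, put $\kappa(f)=\prod_w|w|!^{-\alpha}$, the product being over the words from which $f$ is built. If the layers have degrees $n_j$, then
$$\Big(\frac{\#f}{n!}\Big)^\alpha=\kappa(f)\Big(\frac{n_1!\cdots n_k!}{n!}\Big)^\alpha. \tag{6}$$

Define $\nabla_v(uv)=u$, and let $\nabla_v$ vanish on words not ending in $v$. Then $\nabla_v\nabla_w=\nabla_{vw}$. For a letter $i$, the operator $\nabla_i$ is a derivation of $*$. It is the vertical derivative of [CGP].

## 3. Necessity

In this section, constants $C,C_0$ depend only on $p$ and $d$.

**Lemma 5.** *If $x\in\Omega(r)$ and $f$ is a layered word of degree $n$, then $|\langle x_1,f\rangle|\le(C_0r)^n\kappa(f)$.*

*Proof.* By dilation we may take $r=1$. Put $q=\lfloor p\rfloor$. Write $x^v_{s,t}$ for the coefficients of $x_{s,t}$. For $F\in\mathcal P$, write $F_t=\langle x_t,F\rangle$ and define the Taylor remainders
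$$R^l_{s,t}F=\sum_{|v|\ge l}(\nabla_vF)_s\,x^v_{s,t}.$$
Since $x_t=x_sx_{s,t}$, we have $R^0_{s,t}F=F_t$. Let $[F]$ be the least constant such that
$$|R^l_{s,t}\nabla_wF|\le[F]\,|t-s|^{l\alpha}\qquad\text{for all } s<t \text{ and } l+|w|\le q .$$

(a) *For a word $u$ of length $n$, $[u]\le C^nn!^{-\alpha}$.* Indeed, $R^l_{s,t}\nabla_wu$ is a sum of at most $n+1$ terms $x_{0,s}^{u'}x_{s,t}^{u''}$, where $u=u'u''w$ and $|u''|\ge l$. Also $|u'|!\,|u''|!\ge n!/(3^nq!)$.

(b) *$[F*F']\le C[F][F']$.* The number $R^aF-R^{a+1}F$ is the coefficient of $\lambda^a$ in $\langle x_s\,\delta_\lambda x_{s,t},F\rangle$, where $\delta_\lambda$ is dilation. This polynomial is multiplicative in $F$. Therefore
$$R^l(F*F')=\sum_{a<l}(R^aF-R^{a+1}F)\,R^{l-a}F'+R^lF\,R^0F' .$$
Combine this with the Leibniz rule for $\nabla_w$.

(c) *$[Fi]\le C[F]$ for a letter $i$.* We have $\nabla_{wj}(Fi)=\mathbf 1_{i=j}\nabla_wF$, so only the remainders of $Fi$ itself need estimating. Put $E_{s,t}=R^{q+1}_{s,t}(Fi)$. Expanding $x_{s,t}=x_{s,u}x_{u,t}$ gives
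$$E_{s,t}-E_{s,u}-E_{u,t}=\sum_{|v|<q}\big(R^{q-|v|}_{s,u}\nabla_vF\big)\,x^{vi}_{u,t}.$$
Let $\theta=(q+1)\alpha>1$. The quantity $Q=\sup|E_{s,t}|/|t-s|^\theta$ is finite, because $E_{s,t}$ is a finite sum of terms of order $|t-s|^\theta$. Taking $u$ to be the midpoint gives $Q\le2^{1-\theta}Q+C[F]$, so $Q\le C[F]$. Adding the terms $(\nabla_vF)_sx^{vi}_{s,t}$ with $l\le|v|+1\le q$ gives the bound for $1\le l\le q$. Finally, $R^0_{s,t}(Fi)=R^1_{0,t}(Fi)$.

(d) *$[Fm]\le C^{n}\kappa(m)[F]$ for a monomial $m$ of degree $n\ge1$.* Sorting by the first letter writes $m$ as a sum of at most $n$ terms $i\,(w_1*\dots*w_a)$. In each term, the letter $i$ has been removed from the front of one factor of $m$. We have
$$F\,i\,(w_1*\dots*w_a)=\sum_{w_l=u_lv_l}(-1)^{\sum|u_l|}\big((F*\bar u_1*\dots*\bar u_a)\,i\big)*v_1*\dots*v_a .$$
On signatures of smooth paths this follows from (3) with $k=1$ and $x_{t,1}=x_t^{-1}x_1$. Such signatures separate the elements of $\mathcal P$, so the identity holds in $\mathcal P$. The sum has at most $2^n$ terms, and $\prod_l(|u_l|!\,|v_l|!)^{-\alpha}\le3^n\kappa(m)$. Now apply (a)–(c).

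The lemma follows by applying (d) to each layer in turn, starting from $[\emptyset]=1$. ∎

**Proposition 6.** *For $g\in\mathcal S(L)$, every integer $M\ge1$, and every layered word $f$,*
$$|\langle g,f\rangle|\le2^{(M+1)k}\big((1+2C_0M^{-\alpha})L\big)^n\,(\#f/n!)^\alpha .$$

*Proof.* Take $L=1$ and $g=x_1$ with $x\in\Omega(1)$. Partially order the $n$ letter positions of $f$ as follows: each constituent word is a chain, and each layer precedes the next. Then $f$ is the sum of the words read along the linear extensions of this order. Each subset $P$ of positions defines a layered word $f_P$.

Cut $[0,1]$ into $Mk$ equal intervals $J_l$, and write $x_J$ for the increment over $J$. Since $g=\prod_lx_{J_l}$,
$$\langle g,f\rangle=\sum_\sigma\prod_l\langle x_{J_l},f_{\sigma^{-1}(l)}\rangle ,$$
where $\sigma$ runs over the weakly order-preserving maps from the positions to $\{1,\dots,Mk\}$.

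Given $\sigma$, let $a_j$ be its maximum on layer $j$, and let $a_0=0$. Each word in layer $j$ factors as $w=w'w''w'''$. Here $w'''$ is the part where $\sigma=a_j$, and $w''$ is the part where $a_{j-1}<\sigma<a_j$. On the remaining part $w'$ we have $\sigma=a_{j-1}$. Let $I_j$ be the union of the $J_l$ with $a_{j-1}<l<a_j$. Then $\sum_j|I_j|\le1$.

Group together the maps $\sigma$ with the same $(a_j)$ and the same factorisations. Within a group, the values on the different words $w''$ vary independently. By the shuffle and Chen identities, they sum to $\prod_j\prod_wx_{I_j}^{w''}$. The fibres over the values $a_j$ are fixed layered words, built from the words $w'$ and $w'''$. Apply Lemma 5 to these fibres, and put $\delta=C_0(Mk)^{-\alpha}$. The group contributes at most
$$\prod_j\ \prod_{w\text{ in layer }j}\frac{\delta^{|w'|}\,|I_j|^{\alpha|w''|}\,\delta^{|w'''|}}{(|w'|!\,|w''|!\,|w'''|!)^\alpha}.$$

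By (4), the sum of these bounds over all factorisations is at most $\kappa(f)\prod_jr_j^{n_j}$, where $r_j=|I_j|^\alpha+2\delta$. Minkowski's inequality gives $(\sum_j r_j^p)^\alpha\le1+2C_0M^{-\alpha}$. The multinomial theorem gives
$$\prod_jr_j^{pn_j}\le\frac{n_1!\cdots n_k!}{n!}\Big(\sum_jr_j^p\Big)^n .$$
There are at most $2^{(M+1)k}$ nondecreasing sequences $(a_j)$. Now use (6). ∎

## 4. Construction of the path

**Proposition 7.** *Let $\Phi$ be a state and $\tau_p(\Phi)<L<\infty$. Then $\Phi=\int h\,d\mu(h)$ for a probability measure $\mu$ on $\mathcal S(L)$.*

The proof occupies this section. Call $m/\kappa(m)$, for a monomial $m$, a *normalised monomial*. These include $\emptyset$ and are closed under $*$. With $n=\sum n_j$, put
$$W(n_0,\dots,n_k)=\max\Big\{\prod_j r_j^{n_j}:\ r_j\ge0,\ \sum_j r_j^p\le L^p\Big\}=L^n\prod_{j:\,n_j>0}(n_j/n)^{\alpha n_j}.$$
The first expression shows that $W(\mathbf n+\mathbf n')\le W(\mathbf n)W(\mathbf n')$.

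For each $k\ge0$ there is a constant $A_k$ such that, for all letters $b_j$ and normalised monomials $m_j$ of degrees $n_j\ge0$,
$$|\langle\Phi,m_0b_1m_1\cdots b_km_k\rangle|\le A_kW(n_0,\dots,n_k). \tag{7}$$
Indeed, there are at most $2k+1$ layers. Apply (1), (6) and Stirling's bound $\prod_j n_j!/n!\le(e\sqrt n)^{k+1}\prod_j(n_j/n)^{n_j}$. The polynomial factor is absorbed because $L>\tau_p(\Phi)$.

### 4.1 A measure on $G(L)$

This step is the standard argument for a bounded moment problem. Fix a nonempty word $w$ and $u\in\mathcal P$. Put $\omega=|w|!^\alpha w$ and $c_m=\langle\Phi,u*u*\omega^{*2m}\rangle\ge0$. Cauchy–Schwarz gives $c_m^2\le c_0c_{2m}$, and (7) gives $c_m\le C_uL^{2m|w|}$. Iterating the first inequality yields $c_1\le L^{2|w|}c_0$.

So the shuffle multiplications by words are commuting bounded self-adjoint operators on the Hilbert space defined by $\langle\Phi,u*v\rangle$. They satisfy the shuffle relations. Their joint spectral measure $\mu$ at the vector $\emptyset$ is therefore a probability measure on $G(L)$ with mean $\Phi$.

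It remains to prove that $\operatorname{supp}\mu\subset\mathcal S(L)$.

### 4.2 A compact group

For a tuple $Z=(Z_1,\dots,Z_d)$ of complex square matrices, let $\|Z\|$ be the largest operator norm of a $Z_i$. Put $Z_{i_1\dots i_n}=Z_{i_1}\cdots Z_{i_n}$ and $h(Z)=\sum_wh_wZ_w$. The map $h\mapsto h(Z)$ is a homomorphism on $G_\rho$ and is continuous on $G(L)$. If $B$ is a skew-Hermitian tuple, then $h(B)^*=h^{-1}(B)$, so $h(B)$ is unitary. Consequently, in every matrix size,
$$\|\Phi(B)\|\le1,\qquad\|\Phi(Z)\|\le\sum_n\frac{(dL\|Z\|)^n}{n!^\alpha}\le2\exp\big(\alpha(2dL\|Z\|)^p\big). \tag{8}$$

**Lemma 8.** *There is $c>0$, independent of the matrix size, such that $\|\Phi(B+Z)\|\le e$ whenever $B$ is skew-Hermitian and $\|Z\|\le c(1+\|B\|)^{-p}$.*

*Proof.* Let $\eta=\|Z\|\in(0,1)$. Write $Z=Z'+\mathrm iZ''$, with $Z',Z''$ skew-Hermitian of norm at most $\eta$. For unit vectors $u,v$, consider the entire function $\psi(\zeta)=u^*\Phi(B+Z'+\zeta Z''/\eta)v$.

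By (8), $\log|\psi|\le0$ on $[-1,1]$, and $\log|\psi|\le M:=C(1+\|B\|)^p$ on the unit disc. In the upper half-disc, the semicircle has harmonic measure $\frac4\pi\arctan\eta$ as seen from $\mathrm i\eta$. Hence $\log|\psi(\mathrm i\eta)|\le2M\eta$, which is at most $1$ for small $c$. ∎

Let $B$ range over all real skew-symmetric tuples, of all sizes. Put $\iota(h)=(h(B))_B$. Let $K$ be the closure of $\iota(G_\rho)$ in the product of the corresponding orthogonal groups. It is a compact Hausdorff group, with points $y=(y_B)_B$. Let $\mathcal R_k$ be the algebra of functions on $K^{k+1}$ that are real polynomials in the matrix entries.

Let $\mathcal E_k$ be the space of real formal series $F=\sum F_{w_0,\dots,w_k}\,w_0\otimes\dots\otimes w_k$ whose coefficients grow at most exponentially in the total degree. It is an algebra under the shuffle product in each slot. Each $F\in\mathcal R_k$ has an expansion
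$$F(\iota h_0,\dots,\iota h_k)=\sum F_{w_0,\dots,w_k}(h_0)_{w_0}\cdots(h_k)_{w_k}$$
with coefficients in $\mathcal E_k$. This holds for matrix entries by definition, and products of functions correspond to shuffles of series. The expansion is unique, as one sees by differentiating along products of the exponentials $\exp(te_i)\in G_\rho$.

We thus regard $\mathcal R_k$ as a subalgebra of $\mathcal E_k$. On $\mathcal R_0$,
$$\nabla_i\phi(y)=\tfrac d{dt}\phi\big(y\,\iota(\exp te_i)\big)\big|_{t=0},\qquad\phi_w=\nabla_w\phi(1).$$

For a word $b=b_1\dots b_k$, define
$$c_b(w_0\otimes\dots\otimes w_k)=w_0b_1w_1\cdots b_kw_k,\qquad T_b(F)=\langle\Phi,c_bF\rangle\quad(F\in\mathcal E_k).$$
The last sum converges absolutely, since $|\Phi_w|\le L^{|w|}/|w|!^\alpha$.

Let $\Delta w=\sum_{w=w_0\cdots w_k}w_0\otimes\dots\otimes w_k$. For $\phi\in\mathcal R_0$, the series $\Delta\phi$ is the function $\phi(y_0\cdots y_k)$. When a word is shuffled into $w_0b_1\cdots b_kw_k$, the letters $b_j$ cut it into $k+1$ pieces. Hence
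$$\phi*c_b(F)=c_b(\Delta\phi*F)\qquad(\phi\in\mathcal E_0,\ F\in\mathcal E_k). \tag{9}$$

### 4.3 The functionals $T_b$ are distributions

**Lemma 9.** *For each word $b$ of length $k$ and each finite tuple $\boldsymbol\phi$ in $\mathcal R_k$, there are $C,s$ such that, for all polynomials $P$,*
$$|T_b(P(\boldsymbol\phi))|\le C(1+\deg P)^s\sup_{K^{k+1}}|P(\boldsymbol\phi)| .$$

*Proof.* By taking a direct sum, we may assume that $\boldsymbol\phi$ involves a single tuple $B$, of size $D$. Let $E_m\subset L^2(K)$ be the space of polynomials of degree at most $m$ in the entries of $y_B$, with the inner product of Haar probability measure. Then $\dim E_m\le(m+1)^{D^2}$.

Right translations act orthogonally on $E_m$, so $\nabla_i$ is skew-symmetric there. Its eigenvalues are sums of at most $m$ eigenvalues of $B_i$. Thus $\|\nabla_i\|\le m\|B\|$ on $E_m$.

Let $\delta\in E_m$ represent evaluation at $1$. The sum of the squares of an orthonormal basis is translation invariant, hence constant. So $\|\delta\|^2=\dim E_m$.

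Take unit vectors $\psi_0,\dots,\psi_k\in E_m$. On vectors $v=(v_0,\dots,v_k)\in E_m^{k+1}$, define
$$(\mathbf D_iv)_j=\nabla_iv_j,\qquad(Z_iv)_{j-1}=\mathbf 1_{i=b_j}\,(\delta,v_j)\,\psi_{j-1},\qquad(Z_iv)_k=0 .$$
Then $\mathbf D$ is skew-symmetric and $\|Z\|\le\|\delta\|$. To pass from component $k$ to component $0$, a product must contain exactly $k$ factors $Z$, with letters $b_1,\dots,b_k$ from left to right. Since $(\delta,\nabla_w\psi_j)=(\psi_j)_w$, we obtain for every $\lambda$
$$\Big((\delta,0,\dots,0),\ \Phi(\mathbf D+\lambda Z)(0,\dots,0,\psi_k)\Big)=\lambda^k\,T_b(\psi_0\otimes\dots\otimes\psi_k).$$

Choose $\lambda=c(1+m\|B\|)^{-p}/\|\delta\|$. Lemma 8 then bounds $|T_b(\psi_0\otimes\dots\otimes\psi_k)|$ by $e\|\delta\|\lambda^{-k}$, which grows polynomially in $m$.

Finally, $P(\boldsymbol\phi)\in E_m^{\otimes(k+1)}$ for some $m=O(\deg P)$. Expand it in a product orthonormal basis. There are polynomially many coefficients, each bounded by $\sup|P(\boldsymbol\phi)|$. ∎

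Let $\mathcal C_k$ be the algebra of functions $H(\boldsymbol\phi)$, where $\boldsymbol\phi\in\mathcal R_k^{\,r}$ for some $r$ and $H\in C^\infty(\mathbb R^r)$. We extend $T_b$ to $\mathcal C_k$.

On a closed cube $Q$ containing the range of $\boldsymbol\phi$, expand $H=\sum_\nu a_\nu P_\nu$ in products of Chebyshev polynomials. For every $l$, we have $|a_\nu|\le C_l\|H\|_{C^l(Q)}(1+|\nu|)^{-l}$. Set
$$T_b(H(\boldsymbol\phi))=\sum_\nu a_\nu T_b(P_\nu(\boldsymbol\phi)).$$
By Lemma 9, this converges and defines a compactly supported distribution in $H$. The partial sums of degree $m$ approximate $H(\boldsymbol\phi)$ uniformly, faster than any power of $m$. Lemma 9, applied to the union of two tuples, therefore shows that the value depends only on the function $H(\boldsymbol\phi)$. This gives a linear extension of $T_b|_{\mathcal R_k}$.

Given two disjoint compact subsets of $K^{k+1}$, some function in $\mathcal C_k$ equals $0$ near one and $1$ near the other. To obtain it, apply Urysohn's lemma and Stone–Weierstrass, and compose with a smooth step. Hence $\mathcal C_k$ contains partitions of unity.

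So $T_b$ has a compact support, with the usual two properties:

* $T_b(F)=0$ if $\operatorname{supp}F$ is disjoint from $\operatorname{supp}T_b$.
* Every neighbourhood of a point of $\operatorname{supp}T_b$ supports some $F\in\mathcal C_k$ with $T_b(F)\ne0$.

Put
$$\Sigma_k=\bigcup_{|b|=k}\operatorname{supp}T_b\subset K^{k+1}.$$
Since $T_\emptyset$ is integration against $\iota_*\mu$, we have $\iota(\operatorname{supp}\mu)\subset\Sigma_0$.

### 4.4 Location of the supports

**Lemma 10.** *The map $\iota$ is injective. Every point of $\Sigma_k$ has the form $(\iota h_0,\dots,\iota h_k)$ with $h_j\in G(L)$. If $h_0,\dots,h_k$ are grouped into consecutive blocks with products $h'_0,\dots,h'_l$, then $\sum_j\rho(h'_j)^p\le L^p$.*

*Proof. Step 1: a seminorm.* For $F\in\mathcal E_l$, put
$$\|F\|=\inf\sum_\nu|a_\nu|\,W(\deg m_{\nu,0},\dots,\deg m_{\nu,l}).$$
The infimum is over all expansions $F=\sum_\nu a_\nu\,m_{\nu,0}\otimes\dots\otimes m_{\nu,l}$ in normalised monomials, with finitely many terms in each degree. Expanding in words shows that $\|F\|<\infty$ and that the truncations of $F$ converge to $F$. This seminorm is submultiplicative. By (7), $|T_{b'}(F)|\le A_l\|F\|$ whenever $|b'|=l$.

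*Step 2: density.* For $w=i_1\dots i_n$, let $B_i=\sum_{a:\,i_a=i}(E_{a-1,a}-E_{a,a-1})$, where the $E_{a,a'}$ are matrix units indexed by $0,\dots,n$. The function $\eta^{-n}(y_{\eta B})_{0,n}\in\mathcal R_0$ has the series
$$w+\sum_{|v|>n}\eta^{|v|-n}(B_v)_{0,n}\,v .$$
As $\eta\to0$, this converges to $w$ in the seminorm, in any slot. Hence $\mathcal R_l$ is dense in $\mathcal E_l$. The value of this function at $\iota h$ converges to $h_w$, so $\iota$ is injective.

*Step 3: evaluation is bounded.* Let $y\in\operatorname{supp}T_b$. Let $\pi:K^{k+1}\to K^{l+1}$ multiply the coordinates within each block. Let $b'$ consist of the letters of $b$ that lie between blocks. For $u\in\mathcal R_k$, form $U\in\mathcal E_l$ by concatenating the slots of $u$ within each block, with the remaining letters of $b$ inserted.

Applying (9) in each block gives, for $F\in\mathcal R_l$ and $m\ge0$,
$$\big|T_b\big(u\cdot(F\circ\pi)^m\big)\big|=|T_{b'}(U*F^{*m})|\le A_l\|U\|\,\|F\|^m .$$
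These are the moments of the compactly supported distribution $H\mapsto T_b(u\cdot H(F\circ\pi))$ on $\mathbb R$. Its Fourier transform therefore has exponential type at most $\|F\|$. By the Paley–Wiener–Schwartz theorem, its support lies in $[-\|F\|,\|F\|]$.

Thus $T_b(u\cdot H(F\circ\pi))=0$ whenever $H$ vanishes near this interval. Polynomials are dense in $C^\infty(\mathbb R^r)$, so the same holds for all $u\in\mathcal C_k$. If $u$ is supported in $\{|F\circ\pi|>\|F\|\}$, we can choose such an $H$ with $u\cdot H(F\circ\pi)=u$. Then $T_b(u)=0$. We conclude that
$$|F(\pi y)|\le\|F\|\qquad(F\in\mathcal R_l).$$

*Step 4: conclusion.* By Steps 2 and 3, evaluation at $\pi y$ extends to a unital homomorphism $\Lambda:\mathcal E_l\to\mathbb R$ with $|\Lambda(F)|\le\|F\|$. Restricting $\Lambda$ to the polynomials in slot $j$ defines an element $h_j'\in G$.

Choose nonempty words $w_j$, and put $a_j=(|w_j|!^\alpha|(h_j')_{w_j}|)^{1/|w_j|}$. Apply $\Lambda$ to tensor products of shuffle powers of the normalised words $w_j$. This gives $\prod_j a_j^{n_j}\le W(n_0,\dots,n_l)$ whenever each $|w_j|$ divides $n_j$. Hence
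$$\prod_j(a_j^p)^{\theta_j}\le L^p\prod_j\theta_j^{\theta_j}$$
for every rational probability vector $\theta$. Unless all $a_j$ vanish, let $\theta_j\to a_j^p/\sum_ia_i^p$, keeping $\theta_j=0$ when $a_j=0$. We obtain $\sum_j a_j^p\le L^p$. Taking suprema over the words gives $\sum_j\rho(h'_j)^p\le L^p$.

By continuity of $\Lambda$, we have $\phi((\pi y)_j)=\langle h_j',\phi\rangle$ for all $\phi\in\mathcal R_0$. So $(\pi y)_j=\iota h_j'$. Taking singleton blocks gives the elements $h_j$. Since $\iota$ is an injective homomorphism, the $h_j'$ are their block products. ∎

From now on we regard $\Sigma_k$ as a subset of $G(L)^{k+1}$.

### 4.5 Refining a factorisation

**Lemma 11.** *Fix $N\ge1$ and $\varepsilon>0$. Suppose $(h_0,\dots,h_k)\in\Sigma_k$ and $\rho_N(h_k)\ge2\varepsilon$. Then $h_k=hh'$ for some $h,h'$ with*
$$(h_0,\dots,h_{k-1},h,h')\in\Sigma_{k+1},\qquad\varepsilon<\rho_N(h)<2\varepsilon .$$

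*Proof.* For $\chi\in\mathcal R_0$, sorting words by their last letter gives
$$\chi-\chi(1)=\sum_i(\nabla_i\chi)\,i=\sum_ic_i(\nabla_i\chi\otimes\emptyset).$$
This is the functional Itô formula, written without a path. Let $\pi:K^{k+2}\to K^{k+1}$ multiply the last two coordinates. Applying (9) in the last slot gives, for $F\in\mathcal R_k$,
$$T_b\big(F\cdot(\chi(y_k)-\chi(1))\big)=\sum_iT_{bi}\big((F\circ\pi)\cdot\nabla_i\chi(y_k)\big). \tag{10}$$
By the chain rule and the density of polynomials in $C^\infty(\mathbb R^r)$, identity (10) extends to $F\in\mathcal C_k$ and $\chi\in\mathcal C_0$.

The sets
$$\iota\{h\in G(L):\rho_N(h)\le\varepsilon\}\quad\text{and}\quad\iota\{h\in G(L):\rho_N(h)\ge2\varepsilon\}$$
are compact and disjoint. Choose $\chi\in\mathcal C_0$ equal to $0$ near the first and $1$ near the second. Let $\Sigma'$ be the compact set of points of $\Sigma_{k+1}$ whose coordinate $y_k$ lies in $\bigcup_i\operatorname{supp}\nabla_i\chi$. By Lemma 10, this coordinate lies in $G(L)$, so it satisfies $\varepsilon<\rho_N<2\varepsilon$.

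It suffices to show that $y=(h_0,\dots,h_k)$ lies in $\pi(\Sigma')$. Suppose it does not. Choose $b$ with $y\in\operatorname{supp}T_b$. There is a neighbourhood of $y$ that misses $\pi(\Sigma')$ and on which $\chi(y_k)=1$. Choose $F$ supported there with $T_b(F)\ne0$. The left side of (10) is then $T_b(F)$, while every term on the right vanishes. This is a contradiction. ∎

### 4.6 Passage to the limit

Let $g\in\operatorname{supp}\mu$, so that $g\in\Sigma_0$. Fix $N$ and put $\varepsilon=1/N$. Apply Lemma 11 repeatedly. After $k$ steps, Lemma 10 gives $k\varepsilon^p\le L^p$, so the process stops. We obtain
$$g=h_0\cdots h_k,\qquad(h_0,\dots,h_k)\in\Sigma_k,\qquad\rho_N(h_j)<2/N\ \text{ for all }j.$$

Put $z_j=h_0\cdots h_{j-1}$, so that $z_0=1$ and $z_{k+1}=g$. Define
$$t_j=L^{-p}\max_{0=j_0<\dots<j_m=j}\ \sum_{r=1}^m\rho(z_{j_{r-1}}^{-1}z_{j_r})^p .$$
Then $\rho(z_i^{-1}z_j)\le L(t_j-t_i)^\alpha$ for $i\le j$. By Lemma 10, $0=t_0\le\dots\le t_{k+1}\le1$.

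Let $x^{(N)}_t=z_{j(t)}$, where $j(t)=\max\{j:t_j\le t\}$. This step path takes values in $G(L)$ and runs from $1$ to $g$. Separating the first jump after time $s$ from the later ones gives
$$\rho_N(x^{(N)}_{s,t})\le2/N+L(t-s)^\alpha\qquad(s<t).$$

By Tychonoff's theorem, the sequence $x^{(N)}$ has a cluster point $x$ in $G(L)^{[0,1]}$. Each $\rho_M$ is continuous, and $\rho_M\le\rho_N$ for $N\ge M$. So $\rho_M(x_{s,t})\le L(t-s)^\alpha$ for every $M$. Hence $x\in\Omega(L)$ and $x_1=g$. This proves Proposition 7. ∎

## 5. Proofs of the main results

By the shuffle identity and Stone–Weierstrass, a compactly supported probability measure on $G$ is determined by its mean. We call this fact *uniqueness*.

**Proof of Theorem 3.** An expected signature is a state. The constants in Proposition 6 do not depend on the path. Taking expectations there and letting $M\to\infty$ gives $\tau_p(\Phi)\le L$.

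Conversely, apply Proposition 7 to each $L'>L$. By uniqueness, the measure $\mu$ does not depend on $L'$. By (5), it is supported on $\mathcal S(L)$. The endpoint map $\Omega(L)\to\mathcal S(L)$ is a continuous surjection of compact metrisable spaces. It therefore has a Borel section, which lifts $\mu$ to a law on paths. ∎

**Proof of Theorem 1.** A group-like $g$ is a state. By uniqueness, its only compactly supported representing measure is the point mass at $g$. Theorem 3 therefore says that $g\in\mathcal S(L)$ if and only if $\tau_p(g)\le L$. Since $k\le n$, condition (2) is equivalent to $\tau_p(g)<\infty$. ∎

For $p=1$, the triangle inequality and the case of single words give
$$\tau_1(\Phi)=\limsup_n\Big(n!\max_{|w|=n}|\Phi_w|\Big)^{1/n}. \tag{11}$$
In this case $\Omega(L)$ consists of the lifts of paths whose coordinates are $L$-Lipschitz.

**Proof of Theorem 2.** The implications 1⇒2⇒3 are standard. Assume 3.

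Let $I$ be the unit ball of $V^*$, and let $J:V\to\ell^\infty(I)$ be the canonical isometry. Let $\Gamma_T$ be the set of families $(\gamma^\xi)_{\xi\in I}$ of $T$-Lipschitz functions on $[0,1]$, vanishing at $0$, such that
$$\int_{0<t_1<\dots<t_n<1}d\gamma^{\xi_1}_{t_1}\cdots d\gamma^{\xi_n}_{t_n}=\langle g_n,\xi_1\otimes\dots\otimes\xi_n\rangle$$
for all $n$ and all $\xi_1,\dots,\xi_n\in I$.

These are closed conditions in a compact product space. For $T=L$, Theorem 1 and (11) show that the conditions involving any given finite subset of $I$ can be met. So $\Gamma_L\neq\emptyset$. By compactness, there is a least $T\le L$ with $\Gamma_T\ne\emptyset$. Take $\gamma\in\Gamma_T$. It is a $T$-Lipschitz path in $\ell^\infty(I)$.

It remains to show that $\gamma$ lies in $JV$. We may assume $T>0$. Let $\mathcal A\subset C[0,1]$ be the span of $1$ and the iterated integrals of $\gamma$ over $[0,t]$, as functions of $t$. By the shuffle identity, $\mathcal A$ is an algebra.

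Suppose $\mathcal A$ did not separate two times $s<t$. By Chen's identity, deleting $[s,t]$ would leave the signature unchanged. Rescaling time would then lower $T$, which is impossible. So $\mathcal A$ is dense in $C[0,1]$ by Stone–Weierstrass.

If $a$ is the iterated integral indexed by $\xi_1,\dots,\xi_n$, then
$$\int_0^1a\,d\gamma=J\big((\xi_1\otimes\dots\otimes\xi_n\otimes\mathrm{id})\,g_{n+1}\big)\in JV .$$
We have $\|\int a\,d\gamma\|_\infty\le T\|a\|_{L^1}$, and $JV$ is closed. Approximating $\mathbf 1_{[0,t]}$ in $L^1$ by elements of $\mathcal A$ gives $\gamma_t\in JV$. The path $J^{-1}\gamma$ has length at most $L$ and signature $g$. ∎

**Proof of Proposition 4.** Put $\ell_m=\sum_{j=1}^m(2j+1)$. Since $a_n\to\infty$, we can choose $\varepsilon_m\in(0,1]$ with $\varepsilon_m\ell_m^n\le2^{-m}a_n^n$ for all $n\ge1$. Let
$$g^{(m)}=\prod_{j=1}^m\exp(je_1)\exp(\varepsilon_je_2)\exp(-je_1).$$
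Then
$$g^{(m)}-g^{(m-1)}=g^{(m-1)}\exp(me_1)\big(\exp(\varepsilon_me_2)-1\big)\exp(-me_1).$$
The coefficients of this difference at level $n$ are at most $\varepsilon_m\ell_m^n/n!$ in absolute value. So $g^{(m)}$ converges to some $g\in G$ with the stated decay.

Let $f$ be the layered word whose first layer is the $n$-th shuffle power of the letter $1$, and whose second layer is the letter $2$. By (3), $\langle g,f\rangle=\sum_j\varepsilon_jj^n$. This grows faster than any exponential in $n$, whereas $\#f/(n+1)!\le1$. So (2) fails for every $p$. ∎

This example satisfies $|\langle g,f\rangle|\le a_n^n\,\#f/n!$ for all layered words of degree $n$. So $C^n$ in (2) cannot be replaced by $a_n^n$, however slowly $a_n\to\infty$.

## 6. Inversion by convex programming

Other reconstruction methods are given in [LX, Ge]. Theorem 3 gives a convex method that needs no regularity beyond finite length.

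Let $\gamma:[0,1]\to\mathbb R^d$ be tree-reduced, with $\gamma_0=0$ and signature $g$. Suppose it has length $L$ and constant speed in the $\ell^\infty$ norm. Fix $t\in[0,1]$. For unknowns $(\Psi_w)_{|w|\le2N}$, put $\Psi^\dagger_w=(-1)^{|w|}\Psi_{\bar w}$. For $r\ge0$, consider the system
$$\Psi_\emptyset=1,\qquad\big(\langle\Psi,u*v\rangle\big)_{|u|,|v|\le N}\succeq0,$$
$$|\Psi_w|\le\frac{(tr)^{|w|}}{|w|!},\qquad|(\Psi^\dagger g)_w|\le\frac{((1-t)r)^{|w|}}{|w|!}\qquad(1\le|w|\le2N).$$
For fixed $r$, this is a semidefinite feasibility problem involving only the first $2N$ levels of $g$.

**Corollary 12.** *Let $r_N$ be the least feasible $r$, and let $\Psi^{(N)}$ be any corresponding solution. Then $r_N\uparrow L$, and the first level of $\Psi^{(N)}$ converges to $\gamma_t$.*

*Proof.* The signature of $\gamma|_{[0,t]}$ is feasible for $r=L$. So $r_N$ increases to some $r\le L$. Each coordinate of $\Psi^{(N)}$ is bounded. Let $\Psi$ be any coordinatewise cluster point.

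By Theorem 3 and (11), $\Psi=\mathbb E[h]$, where $h$ is the signature of a random path of length at most $tr$. Then $\Psi^\dagger g=\mathbb E[h^{-1}g]$ is a state of $1$-type at most $(1-t)r$. By Theorem 3 and uniqueness, $h^{-1}g$ is almost surely the signature of a path of length at most $(1-t)r$.

Concatenating the two paths gives a path with signature $g$ and length at most $r$. Up to parametrisation, the tree-reduced path is the unique shortest path from $0$ with this signature [HL]. Hence $r=L$ and $h=S(\gamma|_{[0,t]})$ almost surely. So every cluster point equals $S(\gamma|_{[0,t]})$. ∎

## References

[BG1] H. Boedihardjo, X. Geng, *The tail asymptotics of the Brownian signature*, arXiv:1609.08111.

[BG2] H. Boedihardjo, X. Geng, *SL₂(ℝ)-developments and signature asymptotics for planar paths with bounded variation*, arXiv:2009.13082.

[BGLY] H. Boedihardjo, X. Geng, T. Lyons, D. Yang, *The signature of a rough path: uniqueness*, Adv. Math. 293 (2016).

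[BGS] H. Boedihardjo, X. Geng, N. Souris, *Path developments and tail asymptotics of signature for pure rough paths*, arXiv:1811.12170.

[BGW] H. Boedihardjo, X. Geng, S. Wang, *Cartan's path development, the logarithmic signature and a conjecture of Lyons–Sidorova*, arXiv:2506.18207.

[Bo] H. Boedihardjo, *Decay rate of iterated integrals of branched rough paths*, Ann. Inst. H. Poincaré C 35 (2018).

[CGP] C. Cuchiero, X. Guo, F. Primavera, *Functional Itô-formula and Taylor expansions for non-anticipative maps of càdlàg rough paths*, arXiv:2504.06164.

[CL] I. Chevyrev, T. Lyons, *Characteristic functions of measures on geometric rough paths*, Ann. Probab. 44 (2016).

[DGG] C. Di Bartolo, R. Gambini, J. Griego, *The extended loop group: an infinite dimensional manifold associated with the loop space*, Comm. Math. Phys. 158 (1993).

[FV] P. Friz, N. Victoir, *Multidimensional Stochastic Processes as Rough Paths*, Cambridge University Press, 2010.

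[Ge] X. Geng, *Reconstruction for the signature of a rough path*, Proc. London Math. Soc. 114 (2017).

[Gu] M. Gubinelli, *Ramification of rough paths*, J. Differential Equations 248 (2010).

[HL] B. Hambly, T. Lyons, *Uniqueness for the signature of a path of bounded variation and the reduced path group*, Ann. of Math. 171 (2010).

[LG] N. Li, X. Gao, *Exact signature tail asymptotics for pure rough paths*, arXiv:2606.30055.

[LX] T. Lyons, W. Xu, *Inverting the signature of a path*, J. Eur. Math. Soc. 20 (2018).

[Ly] T. Lyons, *Differential equations driven by rough signals*, Rev. Mat. Iberoamericana 14 (1998).

[LZ] E. Le Donne, R. Züst, *Space of signatures as inverse limits of Carnot groups*, arXiv:1910.04589.

[Me] F. Medwed, *Recovering the length of a path from its signature*, arXiv:2611.08030.

[MPS] F. Medwed, S. Paycha, A. Schmeding, *Metric geometry of the signature group for p-variation rough paths*, arXiv:2609.10875.

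[Zh] G. Zhao, *Stochastic operator algebras: intrinsic cumulant geometry*, arXiv:2606.29292.
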